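\documentclass[a4paper]{article}
\usepackage{amsthm,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\teta}{\vartheta}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\dive}{div}
\newcommand{\step}[1]{\smallskip\noindent{\bf #1.}~~}

\begin{document}

\title{The sharp dimension bound for the singular times\\
of the weak inverse mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider proper weak solutions of the inverse mean curvature flow in
Riemannian manifolds of dimension at most seven. We show that a time is
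singular if and only if the flow jumps or the zero set of the mean curvature
fails to be strictly stable, and that the singular times have upper box
dimension at most $1/3$. An example in $\RR^3$ shows that the value $1/3$ is
attained.
\end{abstract}

\noindent{\bf AMS (MOS) subject classification:}~~53E10, 35B65, 35K67.

\section{Introduction}

The inverse mean curvature flow moves a closed hypersurface along its outer
normal with speed $1/H$, where $H$ is the mean curvature. Classical solutions
break down when $H$ reaches zero. For their proof of the Riemannian Penrose
inequality, Huisken and Ilmanen \cite{HI1} introduced weak solutions. Here the
evolving hypersurfaces, or {\sl leaves}, are level sets of a Lipschitz
function, and a leaf {\sl jumps}\/ as soon as it can be enclosed by another
hypersurface of the same area. The precise setting is recalled in the next
section; see also \cite{We,Xu}.

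In ambient dimension at most seven the leaves are of class $C^{1,\alpha}$
\cite{HI1}, and in fact $C^{1,1}$ \cite{He}. Smoothness has been obtained when
they are star-shaped or nearly round. This covers large times in Euclidean
space \cite{HI2}, in Schwarzschild space \cite{LW}, in asymptotically
hyperbolic $3$-manifolds \cite{SZ} and in asymptotically flat manifolds
\cite{HW}, as well as the flow near a point source \cite{MZ}; an anisotropic
version is given in \cite{GWZ}. These results leave open the range of times in
which jumps actually occur. Does the flow become smooth again after a jump, and
how large can the set of singular times be?

The purpose of this paper is to answer these questions for arbitrary proper
weak solutions in dimension at most seven. Our first result characterizes the
regular times: the flow is smooth near a time $t$ exactly when it does not jump
at $t$ and the set $\{H=0\}$ is strictly stable. Under the same stability
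condition the flow becomes smooth immediately after a jump, and immediately
after leaving a minimal surface. The proof rests on the equation
\begin{equation}\label{evolH}
 H_t+\Delta\frac1H=-\big(|A|^2+\Ric(\nu,\nu)\big)\frac1H ,
\end{equation}
whose principal part is the very fast diffusion operator of the Penrose-Fife
heat equation, with $H$ in the role of the temperature. For that model,
Schimperna, Segatti and Zelik \cite[Lemmas 3.2 and 3.3]{SSZ} bound the
temperature away from zero by a Moser iteration on its inverse, using a
generalized Poincar\'e inequality to make up for the lack of coercivity. We
transplant their method. The new difficulty is that the right hand side of
\eqref{evolH} is as strong as the diffusion. It is handled by a Poincar\'e
inequality that follows from stability.

Our main results concern the size of the singular set. The scaling of
\eqref{evolH} suggests the exponent $1/2$, as in the Leray-Scheffer theory of
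the Navier-Stokes equations \cite{Sc}. The correct exponent turns out to be
$1/3$. Indeed, at a singular time the area has an almost neutral direction, so
that sweeping a volume $\sigma$ costs an area of order $\sigma^3$ only; and in
this flow area measures time. The count is then the one that bounds the
critical values of a $C^3$ function of one variable (cf.~\cite{Yo}). Finally,
we construct a $C^{1,1}$ initial surface in $\RR^3$ whose jump times have upper
box dimension exactly $1/3$. In particular, even in Euclidean space a weak flow
need not consist of finitely many smooth pieces.

Section~\ref{sec:main} contains the hypotheses and the statements, and
Section~\ref{sec:proofs} is devoted to the proofs.

\section{Main results}\label{sec:main}

Let $(M,g)$ be a smooth, complete, connected and noncompact Riemannian manifold
of dimension $n+1$, with $1\le n\le6$. We write $|\cdot|$ for both volume and
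area. A locally Lipschitz function $u$ is a {\sl weak solution}\/ of
$\dive(\nabla u/|\nabla u|)=|\nabla u|$ in an open set $\Omega$ if
\begin{equation}\label{weak}
 \int_K\big(|\nabla u|+u|\nabla u|\big)\le\int_K\big(|\nabla v|+v|\nabla u|\big)
\end{equation}
for every compact $K\subset\Omega$ and every locally Lipschitz $v$ that equals
$u$ outside $K$. Let $E_0\subset M$ be a nonempty bounded open set of class
$C^{1,1}$. Throughout the paper, $u$ is a {\sl proper weak flow}\/ starting
from $E_0$. This means that $u$ is locally Lipschitz on $M$, $E_0=\{u<0\}$, $u$
is a weak solution in $M\setminus\overline{E_0}$, and $u\to+\infty$ at
infinity. We set
\[
 E_t:=\{u<t\},\quad E_t^+:=\operatorname{int}\{u\le t\},\quad
 \Sigma_t:=\partial E_t,\quad\Sigma_t^+:=\partial E_t^+ .
\]
The {\sl leaves}\/ are the $\Sigma_t$ with $t>0$ and the $\Sigma_t^+$ with
$t\ge0$. The following facts are proved in \cite[Sections 1 and 2]{HI1}; see
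also the summary in \cite[Section 2]{We}.

\begin{theorem}[Huisken-Ilmanen]\label{teo:HI}
{\rm(a)} Every leaf bounds a set of class $C^{1,\alpha}$ for some $\alpha>0$,
and $\overline{E_t^+}=\{u\le t\}$. In the $C^1$ sense, $\Sigma_s\to\Sigma_t$ as
$s\nearrow t$ and $\Sigma_s\to\Sigma_t^+$ as $s\searrow t$.

{\rm(b)} For a.e.~$t>0$, the weak mean curvature of $\Sigma_t$ equals
$|\nabla u|$ and is positive almost everywhere. All leaves satisfy
$0\le H\le\Lambda$, with $\Lambda$ locally uniform in $t\ge0$. The set
$\Sigma_t^+\setminus\Sigma_t$ is a smooth minimal hypersurface.

{\rm(c)} We have $|\Sigma_0^+|\le|\Sigma_0|$ and
$|\Sigma_t|=|\Sigma_t^+|=e^t|\Sigma_0^+|$ for $t>0$. If $E$ is the set bounded
by a leaf and $G\supset E$ is bounded and has finite perimeter, then
\begin{equation}\label{outmin}
 \int_{G\setminus E}|\nabla u|\le|\partial^*G|-|\partial E| .
\end{equation}

{\rm(d)} Smooth solutions with nonvanishing gradient are weak solutions. If $v$
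is a weak solution, so are $v+t$ and $\min\{v,t\}$ for $t\in\RR$. If $v_1,v_2$
are weak solutions in $\Omega$ and $\{v_1>v_2\}\Subset\Omega$, then
$v_1\le v_2$.
\end{theorem}

By (b) and elliptic regularity, the leaves are of class $W^{2,q}$ for every
$q<\infty$. Hence their second fundamental form $A$ is well defined.

\begin{definition}
A time $t>0$ is a {\sl jump time}\/ if $\Sigma_t\ne\Sigma_t^+$. It is
{\sl regular}\/ if $u$ is smooth and $\nabla u\ne0$ near $\{u=t\}$. We denote
by $\cS$ the set of {\sl singular}\/ (that is, not regular) times. A leaf
$\Sigma$ is {\sl nondegenerate}\/ if
\begin{equation}\label{stab}
 \int_\Sigma|\nabla\psi|^2-\big(|A|^2+\Ric(\nu,\nu)\big)\psi^2>0
\end{equation}
for every nonzero $\psi\in H^1(\Sigma)$ such that $H\psi=0$ almost everywhere.
\end{definition}

Since $u$ is proper, $\cS$ is closed in $(0,\infty)$. A leaf with $H>0$ almost
everywhere is nondegenerate, and so is a strictly stable minimal hypersurface.
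Our first result identifies $\cS$.

\begin{theorem}\label{teo:reg}
{\rm(i)} If $t_*\ge0$ and $\Sigma_{t_*}^+$ is nondegenerate, there are
$\eta,c>0$ such that every $t\in(t_*,t_*+\eta)$ is regular and
$H\ge c\sqrt{t-t_*}$ on $\Sigma_t$.

{\rm(ii)} A time $t_*>0$ is regular if and only if it is not a jump time and
$\Sigma_{t_*}$ is nondegenerate.
\end{theorem}

To measure $\cS$, let $\mathcal N(X,\tau)$ be the largest number of points of a
bounded set $X\subset\RR$ with mutual distances at least $\tau$. The upper box
dimension of $X$ is
$\overline{\dim}_BX:=\limsup_{\tau\searrow0}\log\mathcal N(X,\tau)/\log(1/\tau)$.
It dominates the Hausdorff dimension.

\begin{theorem}\label{teo:dim}
For all $T>0$ and $\beta>1/3$ there is $c>0$ such that
\begin{equation}\label{volume}
 \big|\{t\le u<t+\tau\}\big|\ge c\,\tau^\beta
 \qquad\text{for all }t\in\cS\cap(0,T],\ \tau\in(0,1].
\end{equation}
Consequently, $\overline{\dim}_B\big(\cS\cap(0,T]\big)\le1/3$. In particular,
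the flow is smooth near almost every time.
\end{theorem}

The last result shows that this bound cannot be improved.

\begin{theorem}\label{teo:ex}
There is a bounded, mean convex open set $E_0\subset\RR^3$ of class $C^{1,1}$
such that, for every $T>0$, the jump times in $(0,T]$ of the proper weak flow
starting from $E_0$ have upper box dimension $1/3$.
\end{theorem}

\begin{remark}
Let $g=dr^2+\psi(r)^2g_{S^n}$, with $\psi$ smooth and nondecreasing. Then
$u=n\log\psi$ satisfies \eqref{weak}, because
$\dive\partial_r=\partial_ru=|\nabla u|$. Its singular times are its critical
values. Thus $\cS$ can be a Cantor set for smooth data, and a point where
$\psi=1+(r-r_0)^3$ shows that \eqref{volume} fails for $\beta<1/3$.
\end{remark}

\begin{remark}
In Theorem~\ref{teo:ex} the jump times accumulate at $t=0$. We do not know
whether $\overline{\dim}_B\cS$ can be positive for smooth initial data, nor
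whether the Hausdorff dimension of $\cS$ can be positive.
\end{remark}

\section{Proofs}\label{sec:proofs}

The letters $c$ and $C$ stand for positive constants that may change from line
to line.

\subsection{Proof of Theorem~\ref{teo:reg}}\label{sec:reg}

As in \cite{HI2}, we approximate a leaf by smooth strictly mean convex
hypersurfaces, run the classical flow, and identify the limit by uniqueness.
The main task is a lower bound for $H$ that does not depend on the
approximation.

\step{The flow of graphs}
Let $\Sigma_*$ be one of the leaves $\Sigma_{t_*}$, $\Sigma_{t_*}^+$. Smoothing
a defining function of $\Sigma_*$ and following a smooth transversal vector
field, we obtain a smooth collar $U\cong\Gamma\times(-1,1)$. Here $\Gamma$ is a
closed manifold, on which we fix a metric. In the coordinates $(x,z)$ of $U$,
the leaf $\Sigma_*$ is the graph of a function $w_*$ with $|w_*|<1/2$, and the
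set it bounds lies below.

For small $\eta>0$, let $I:=(t_*-\eta,t_*)$ if $\Sigma_*=\Sigma_{t_*}$ and
$I:=(t_*,t_*+\eta)$ if $\Sigma_*=\Sigma_{t_*}^+$. If $t_*>0$ is not a jump
time, we may also take $I:=(t_*-\eta,t_*+\eta)$. By Theorem~\ref{teo:HI}(a),
for $t\in I$ the leaves $\Sigma_t,\Sigma_t^+$ are the graphs of functions
$w(t)\le w^+(t)$, which tend to $w_*$ in $C^1$ as $t\to t_*$.

Let $J\,dx\,dz$ be the volume element and $F(x,z,\xi):=J\,|dz-\xi|_g$. The area
of the graph of $v$ and its first variation are
\[
 \cA(v)=\int_\Gamma F(x,v,Dv),\qquad \teta[v]:=-\dive F_\xi+F_z=JH .
\]
We work in the range $|v|\le3/4$, $|Dv|\le\|Dw_*\|_\infty+1$. There $F\ge c$,
$F_{\xi\xi}\ge c$, and the derivatives of $F$ are bounded. If $\teta[v]$ is
bounded, the estimates of De Giorgi-Nash and Calder\'on-Zygmund \cite{GT} bound
$v$ in $W^{2,q}$ and $C^{1,\alpha}$ for all $q<\infty$, $\alpha<1$. By
interpolation, two such functions satisfy
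\begin{equation}\label{interp}
 \|Dv_1-Dv_2\|_\infty\le C\|v_1-v_2\|_\infty^{\alpha/(1+\alpha)} .
\end{equation}
The second variation of $\cA$ at $v$ is
\[
 Q_v(\phi,\chi):=\int_\Gamma F_{\xi\xi}(D\phi,D\chi)
 +F_{z\xi}\cdot(\phi D\chi+\chi D\phi)+F_{zz}\phi\chi ,
\]
and $Q_v(\phi):=Q_v(\phi,\phi)\ge c\|D\phi\|_2^2-C\|\phi\|_2^2$. Let
$\psi=\phi\,g(\partial_z,\nu)$ be the normal component of the variation. The
usual formula for the variation of $H$ gives, on the graph $\Sigma$ of $v$,
\[
 Q_v(\phi)=\int_\Sigma|\nabla\psi|^2-\big(|A|^2+\Ric(\nu,\nu)\big)\psi^2
 +\int_\Sigma H\big(\psi\phi\,\partial_z\log J
 -\dive_\Sigma(\psi\phi\,\partial_z^\top)\big).
\]
By density this holds for $v\in W^{2,q}$, with $q$ large, and $\phi\in H^1$.
The last integral vanishes when $H\phi=0$. So, for such $\phi$ and in any
collar, $Q_v(\phi)$ is the integral in \eqref{stab}.

For graphs, the classical flow reads $v_t=F/\teta[v]$. Setting $f:=v_t$, we get
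\begin{equation}\label{PF}
 \teta=F/f,\qquad\int_\Gamma\teta_t\,\chi=Q_v(f,\chi)\quad\text{for all }\chi\in H^1 ,
\end{equation}
which has the structure of the heat equation in \cite{SSZ}. The leaves
corresponding to $t\in I$ satisfy $0\le\teta\le\Lambda_0$ for some $\Lambda_0$.
By \eqref{evolH} and the maximum principle, $\max H^2$ grows at most linearly
along a classical flow. Hence there is $\Lambda_1$ such that a classical flow
in the above range, starting with $\teta\le\Lambda_0+1$, has $\teta<\Lambda_1$
up to time $1$. In particular, $f\ge c_0>0$. We define
\[
 \cU_\rho:=\big\{v:\ \|v-w_*\|_{C^1}\le\rho,\ \ 0\le\teta[v]\le\Lambda_1\big\}.
\]
In the rest of this subsection $\Sigma_*$ is assumed to be nondegenerate.

\step{A generalized Poincar\'e inequality}
The next lemma takes the place of \cite[Lemma 3.2]{SSZ}.

\begin{lemma}\label{lem:poinc}
There are $\rho,\kappa,C>0$ such that, for all $v\in\cU_\rho$ and
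$\phi\in H^1(\Gamma)$,
\[
 \kappa\|\phi\|_{H^1}^2\le Q_v(\phi)+C\Big(\int_\Gamma\teta[v]\,|\phi|\Big)^2 .
\]
\end{lemma}

\begin{proof}
Otherwise there are $v_j\in\cU_{1/j}$ and $\phi_j$ with $\|\phi_j\|_{H^1}=1$
and $Q_{v_j}(\phi_j)+j(\int\teta[v_j]|\phi_j|)^2<1/j$. Along a subsequence,
$\phi_j\to\phi$ weakly in $H^1$ and strongly in $L^2$, and
$\teta[v_j]\to\teta[w_*]$ weakly$^*$ in $L^\infty$. Since $Q_{v_j}(\phi_j)$ is
bounded, $\teta[w_*]\phi=0$. By lower semicontinuity, $Q_{w_*}(\phi)\le0$. Thus
$\phi=0$, by nondegeneracy. But then
$Q_{v_j}(\phi_j)\ge c\|D\phi_j\|_2^2-C\|\phi_j\|_2^2\to c$, a contradiction.
\end{proof}

\step{Uniform bound for the speed}
We now adapt the iteration of \cite[Lemma 3.3]{SSZ}.

\begin{lemma}\label{lem:moser}
Let $v$ be a classical flow on $[0,\tau]$, $\tau\le1$, with values in
$\cU_\rho$. Then $f(\cdot,\tau)\le C\tau^{-1/2}$, where $C$ is independent of
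$v$ and $\tau$.
\end{lemma}

\begin{proof}
We take $\chi=f^{p+1}$ in \eqref{PF}, with $p>0$. Setting $h:=f^{(p+2)/2}$ and
$\dot F:=F_zf+F_\xi\cdot Df$, we obtain
\begin{equation}\label{energy}
 \frac1p\frac{d}{dt}\int_\Gamma Ff^p+Q_v(h)
 -\frac{p^2}{(p+2)^2}\int_\Gamma F_{\xi\xi}(Dh,Dh)
 =\frac{p+1}p\int_\Gamma\dot Ff^p ,
\end{equation}
and we note that $|\dot F|f^p\le Cf^{p/2}\big(h+|Dh|/(p+2)\big)$.

First we take $p=p_0\in(0,1)$ so small that the negative term in
\eqref{energy} is at most $\frac\kappa2\|Dh\|_2^2$ in size. Let
$Y:=\int Ff^{p_0}$. Since $\teta h=Ff^{p_0/2}$, we have
$(\int\teta h)^2\le CY$. Lemma~\ref{lem:poinc} and Young's inequality then give
\[
 Y'+c\|h\|_{H^1}^2\le CY .
\]
By H\"older's inequality, $\|h\|_2^2=\int f^{p_0+2}\ge cY^{1+2/p_0}$. It
follows that $Y(t)\le Ct^{-p_0/2}$, whatever $Y(0)$ is. Integrating once more,
\begin{equation}\label{start}
 \int_{\tau/2}^\tau\int_\Gamma f^{p_0+2}\le C\tau^{-p_0/2}.
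\end{equation}

For general $p\ge p_0$ we use $1-p^2/(p+2)^2\ge2/(p+2)$ and
$f^{p/2}\le h/c_0$. Then \eqref{energy} yields
\begin{equation}\label{energyp}
 \frac{d}{dt}\int_\Gamma Ff^p+c\|h\|_{H^1}^2\le Cp^2\int_\Gamma f^{p+2},
\end{equation}
with constants independent of $p$. Let $d:=\max\{n,3\}$, $\lambda:=1+2/d$, and
\[
 p_k:=\lambda^kp_0,\qquad\tau_k:=\Big(\frac34-2^{-k-2}\Big)\tau,\qquad
 X_k:=\tau^{-p_k/2}+\int_{\tau_k}^\tau\int_\Gamma f^{p_k+2}.
\]
We multiply \eqref{energyp}, for $p=p_k$, by a Lipschitz function of time that
rises from $0$ to $1$ on $[\tau_k,\tau_{k+1}]$. Using
$\tau^{-1}f^p\le f^{p+2}+\tau^{-1-p/2}$, we get
\[
 \sup_{[\tau_{k+1},\tau]}\int_\Gamma f^{p_k}
 +\int_{\tau_{k+1}}^\tau\|h\|_{H^1}^2\le C^{k+1}X_k .
\]
The H\"older and Sobolev inequalities give
$\int f^{p_{k+1}+2}\le C(\int f^{p_k})^{2/d}\|h\|_{H^1}^2$. Therefore
$X_{k+1}\le C^{k+1}X_k^\lambda$, and $X_k^{\lambda^{-k}}\le CX_0$ by induction.
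Letting $k\to\infty$ and using \eqref{start}, we conclude that
$f\le(CX_0)^{1/p_0}\le C\tau^{-1/2}$ on $[3\tau/4,\tau]$.
\end{proof}

\step{Existence time}
Let $v(0)\in\cU_{\rho/2}$ be smooth, with $0<\teta[v(0)]\le\Lambda_0+1$. The
equation is parabolic at $v(0)$, so a classical flow exists for a short time.
While it stays in $\cU_\rho$ and $t\le1$, Lemma~\ref{lem:moser} gives
\begin{equation}\label{speed}
 c_0\le v_t\le Ct^{-1/2},\qquad 0\le v(t)-v(0)\le C\sqrt t .
\end{equation}
By \eqref{interp}, the flow cannot leave $\cU_\rho$ before a time $\delta>0$
that is independent of $v(0)$.

Away from $t=0$, substituting $f=F/\teta$ in \eqref{PF} gives a uniformly
parabolic equation in divergence form for $\teta$. Its lower order terms are
bounded in $L^\infty_tL^q_x$ for all $q<\infty$. Hence $\teta$ is uniformly
H\"older continuous \cite[Ch.~III, Thm.~10.1]{LSU}. The elliptic Schauder
estimates and \eqref{speed} then bound $v$ in $C^{2+\gamma,1+\gamma/2}$ for
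some $\gamma>0$, and the parabolic ones bound all higher derivatives. Thus the
flow exists on $[0,\delta]$, with bounds on every $[\tau,\delta]$, $\tau>0$,
that do not depend on $v(0)$.

\step{Approximation of a leaf}
We take $\eta<\delta/2$ so small that, for all $t\in I$,
\begin{equation}\label{close}
 \|w(t)-w_*\|_{C^1}<\min\{\rho,c_0\delta\}/4 .
\end{equation}
Let $t_0\in I$ be such that $w_0:=w(t_0)$ has $\teta_0:=\teta[w_0]>0$ almost
everywhere. By Theorem~\ref{teo:HI}(b), almost every $t_0$ will do.

Fix $q>n$. The map $v\mapsto\teta[v]+Kv$ is $C^1$ from $W^{2,q}$ to $L^q$ near
$w_0$. Its derivative at $w_0$ is elliptic, with continuous leading
coefficients and lower order coefficients in $L^q$, so it is Fredholm of index
zero. For large $K$ it is injective, by the lower bound for $Q_{w_0}$. Hence
the map is a local diffeomorphism.

For small $\eps>0$ we choose smooth functions $\teta_\eps$ and $w_\eps$ with
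\[
 \eps\le\teta_\eps\le\Lambda_0+\eps,\qquad
 \|\teta_\eps-\max\{\teta_0,\eps\}\|_q+\|w_\eps-w_0\|_\infty\le\eps^2 .
\]
Then $\|\teta_\eps-\teta_0\|_q\le\eps^2+\eps|\{\teta_0<\eps\}|^{1/q}=o(\eps)$.
So the equation $\teta[v_\eps]+Kv_\eps=\teta_\eps+Kw_\eps$ has a solution with
$\|v_\eps-w_0\|_{C^1}=o(\eps)$. This solution is smooth, and
$\teta[v_\eps]=\teta_\eps+o(\eps)$ uniformly, whence
$0<\teta[v_\eps]\le\Lambda_0+1$.

We run the classical flow from $v_\eps$, starting at time $t_0$, and let
$\eps\to0$ along a subsequence. This gives a flow $\tilde w$, continuous on
$[t_0,t_0+\delta]$ and smooth for $t>t_0$, such that $\tilde w(t_0)=w_0$ and
$c_0\le\tilde w_t\le C(t-t_0)^{-1/2}$.

\step{Conclusion of the proof}
Define $\tilde u$ on $\Omega:=\{w_0<z<\tilde w(t_0+\delta)\}$ by
$\tilde u(x,\tilde w(x,t))=t$, and let $s\in I$, $s>t_0$. By \eqref{close},
$w(s)<w_0+c_0\delta\le\tilde w(t_0+\delta)$. So the weak solutions
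$\min\{u,s\}$ and $\min\{\tilde u,s\}$ both equal $t_0$ on the lower boundary
of $\Omega$ and $s$ on the upper one. By Theorem~\ref{teo:HI}(d), they
coincide. Hence every $t\in I$ with $t>t_0$ is regular, and
$H\ge c\sqrt{t-t_0}$ on $\Sigma_t$. Letting $t_0\searrow\inf I$, we obtain (i)
and the ``if'' part of (ii). Conversely, at a regular time the set $\{u=t_*\}$
is a smooth hypersurface with $H=|\nabla u|>0$. \qed

\subsection{Proof of Theorem~\ref{teo:dim}}

Given \eqref{volume}, the dimension bound is immediate. If the times
$t_i\in\cS\cap(0,T]$ are $\tau$-separated, the sets $\{t_i\le u<t_i+\tau\}$ are
disjoint subsets of $E_{T+1}$, so there are at most $C\tau^{-\beta}$ of them.

By compactness, $(0,T]$ is covered by finitely many intervals $I$ as in
Subsection~\ref{sec:reg}, together with finitely many jump times. At the
latter, \eqref{volume} is trivial. So we fix one interval $I$, its collar $U$,
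and $\eps\in(0,1/5)$. Let $t\in\cS\cap I$, $\tau\in(0,1]$, and
\[
 V:=\big|\{t\le u<t+\tau\}\big|,\qquad\sigma:=KV ,
\]
where $K\ge1$ will be chosen at the end. We prove that
$\tau\le C\sigma^{3-5\eps}$, with constants independent of $t$, $\tau$ and $K$.
We may assume that $\sigma$ is small.

\step{A distinguished variation}
We first construct in $U$ a nonzero $\phi_0\in H^1(\Gamma)$ with
\begin{equation}\label{phi0}
 \phi_0\ge0,\qquad\teta[w^+(t)]\,\phi_0=0,\qquad\|\phi_0\|_\infty\le C\|\phi_0\|_1 .
\end{equation}
If $t$ is a jump time, let $\phi_0:=w^+(t)-w(t)$. By Theorem~\ref{teo:HI}(b),
$\teta[w^+(t)]=0\le\teta[w(t)]$ on $\{\phi_0>0\}$. Hence
$\int_0^1Q_{w(t)+s\phi_0}(\phi_0,\chi)\,ds\le0$ for every $\chi\ge0$ that
vanishes where $\phi_0$ does.

If $t$ is not a jump time, the leaf is degenerate by
Theorem~\ref{teo:reg}(ii). Then we let $\phi_0\ge0$ minimize $Q_{w(t)}$ among
the functions with $\teta[w(t)]\phi=0$ and $\|\phi\|_2=1$. The minimum is
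nonpositive, so $Q_{w(t)}(\phi_0,\chi)\le0$ for the same $\chi$, and in
particular $Q_{w(t)}(\phi_0)\le0$.

In both cases we may take $\chi=\phi_0\min\{\phi_0,k\}^p$. The elliptic Moser
iteration (as in \cite[Thm.~8.15]{GT}) gives
$\|\phi_0\|_\infty\le C\|\phi_0\|_2$, which implies \eqref{phi0}. For a jump we
also obtain $\|\phi_0\|_\infty\le CV\le C\sigma$.

\step{An adapted collar}
In $U$, the Taylor expansion of the area contains a cubic term in $D\phi_0$
that we cannot control. We remove it by a change of collar. Let
$\alpha:=1/(1+\eps)$, and let $\Gamma'$ be the graph of a mollification of
$w^+(t)$ at scale $\sigma^{1+\eps}$. By the $C^{1,\alpha}$ bound, $\Gamma'$ is
$C\sigma$-close to $\Sigma_t^+$ in $C^1$, and its curvature is at most
$C\sigma^{-\eps}$. Its Fermi coordinates $(x,z)$ are therefore defined for
$|z|\le c\sigma^\eps$. In these coordinates $g=dz^2+\gamma_z$, and the Jacobi
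equation gives
\[
 F=J\sqrt{1+|\xi|_{\gamma_z}^2},\qquad
 |\partial_z^kJ|+|\partial_z^k\gamma_z^{-1}|\le C\sigma^{-k\eps}\quad(k\le3).
\]
From now on all symbols refer to this collar. The leaves $\Sigma_t^+$ and
$\Sigma_t$ are the graphs of functions $w^+$ and $w$. By the previous step and
\eqref{interp},
\begin{equation}\label{small}
 |w^+|+|Dw^+|+|w|\le C\sigma,\qquad|Dw|^2\le C\sigma^{1-\eps}.
\end{equation}

Let $|z|,|\xi|,|h|\le C\sigma$, and let $k$ be an arbitrary covector. Denote by
$\cR$ the difference between $F(x,z+h,\xi+k)$ and its second order Taylor
polynomial at $(z,\xi)$. We claim that
\begin{equation}\label{taylor}
 -C\sigma^{1-3\eps}(h^2+|k|^2)-C|k|^4\le\cR\le C\sigma^{1-3\eps}(h^2+|k|^2).
\end{equation}
To see this, write $F=F_1-F_2$ with $F_1:=J(1+|\xi|_{\gamma_z}^2/2)$, so that
$0\le F_2\le C|\xi|^4$. Since $F_1$ is quadratic in $\xi$, its remainder is
$O(\sigma^{-3\eps}|h|(h^2+|k|^2))$. If $|k|\le\sigma$, the remainder of $F_2$
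is $O(\sigma^{-3\eps}(|h|+|k|)^3)$. If $|k|\ge\sigma$, the Taylor polynomial of
$F_2$ is $O(\sigma^{2-2\eps}|k|^2)$, while $0\le F_2(x,z+h,\xi+k)\le C|k|^4$.
This proves \eqref{taylor}.

\step{An almost neutral direction}
We now find $\phi\in H^1(\Gamma')$ such that
\begin{equation}\label{phi}
 0\le\phi\le1,\quad\|\phi\|_1\ge c,\quad\teta[w^+]\phi=0,\quad
 Q_{w^+}(\phi)\le C\sigma^{1-3\eps}\|\phi\|_{H^1}^2 .
\end{equation}
If $t$ is not a jump time, we take the variation that has the same normal
component as $\phi_0$, normalized in $L^\infty$. Then $Q_{w^+}(\phi)\le0$,
because this number does not depend on the collar, and the other properties
follow from \eqref{phi0}.

If $t$ is a jump time, we take $\phi:=(w^+-w)/\|w^+-w\|_\infty$. The maximal
width and the volume of the jump region are comparable in the two collars, so
\eqref{phi0} gives $\|\phi\|_1\ge c$. Moreover, $\cA(w)=\cA(w^+)$ and
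$\teta[w^+](w^+-w)=0$. Expanding at $w^+$, we get
$\frac12Q_{w^+}(w^+-w)=-\int\cR$. The last property in \eqref{phi} now follows
from \eqref{small} and the lower bound in \eqref{taylor}.

Since $Q_{w^+}(\phi)\ge c\|D\phi\|_2^2-C\sigma^{-2\eps}\|\phi\|_2^2$, we deduce
from \eqref{phi} that $\|\phi\|_{H^1}^2\le C\sigma^{-2\eps}$. The upper bound
in \eqref{taylor} then yields
\begin{equation}\label{cubic}
 \cA(w^++\sigma\phi)-\cA(w^+)\le C\sigma^{3-5\eps}.
\end{equation}

\step{Conclusion of the proof}
Let $\ell_x$ be the vertical segment from $w^+(x)$ to $w^+(x)+\sigma\phi(x)$.
By \eqref{outmin} and \eqref{cubic},
\[
 \int_{\Gamma'}\int_{\ell_x}|\partial_zu|\,dz\,dx\le C\sigma^{3-5\eps}.
\]
By \eqref{phi}, the set $P:=\{\phi\ge c_1\}$ has measure at least $c_1$, for
some $c_1>0$. On $\ell_x$ we have $u\ge t$, with equality at the lower end. The
points $x\in P$ for which $u<t+\tau$ on the whole of $\ell_x$ form a set of
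measure at most $CV/(c_1\sigma)=C/(c_1K)$. We fix $K$ so that this is at most
$c_1/2$. For the remaining points of $P$, $\int_{\ell_x}|\partial_zu|\ge\tau$.
Hence $\tau\le CV^{3-5\eps}$. As $\eps$ is arbitrarily small, \eqref{volume}
follows. \qed

\subsection{Proof of Theorem~\ref{teo:ex}}

We use cylindrical coordinates $(r,z)$ in $\RR^3$. The starting point is the
classical fact that the catenoids $C_p:=\{r=p\cosh(z/p)\}$ envelop a cone. We
perturb that cone by small, fast oscillations, and show that each oscillation
forces a jump.

\step{Envelopes of catenoids}
For $0<p\le r$ let $\Phi(p,r):=p\,\omega$, where $\cosh\omega=r/p$ and
$\omega\ge0$. Then $z=\Phi(p,r)$ is the upper half of $C_p$, and
\[
 \Phi_p=\omega-\coth\omega,\qquad\Phi_{pp}=-\frac{\coth^3\omega}p,\qquad
 \Phi_r=\frac1{\sinh\omega},\qquad\Phi_{pr}=\frac{\coth^2\omega}{p\sinh\omega}.
\]
Thus $\max_p\Phi(p,r)=r/\lambda$, where $\lambda:=\sinh\omega_0\approx1.51$ and
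$\omega_0=\coth\omega_0$. For any surface of revolution $r=v(z)$ we have
\begin{equation}\label{firstint}
 \frac{d}{dz}\frac v{\sqrt{1+v'^2}}=v\,v'H .
\end{equation}

Let $p_0\in[1,2)$, and let $N\in C^{1,1}([p_0,10])$ be smooth for $p>p_0$, with
$N''\ge-1/20$. For $p_0\le r\le10$ we set
\begin{equation}\label{env}
 \zeta(r):=\max_{p_0\le p\le r}\big(\Phi(p,r)-N(p)\big).
\end{equation}
As $\Phi_{pp}\le-1/10$, the maximizer $q(r)$ is unique. It is a nondecreasing
Lipschitz function, and $\zeta'=q/\sqrt{r^2-q^2}$. So, for the surface
$z=\zeta(r)$, the quantity differentiated in \eqref{firstint} is $q$. Where
$q>p_0$, we have
\begin{equation}\label{Henv}
 N'(q)=\omega-\coth\omega,\qquad rH=q'=\frac{\Phi_{pr}}{N''-\Phi_{pp}}>0 .
\end{equation}
If $N(p_0)\le0$, we define the {\sl profile}\/ $W$ of $N$ by $W:=p_0$ on
$[0,-N(p_0)]$ and $W:=\zeta^{-1}$ on $[-N(p_0),\zeta(10)]$. We also set
$a(v):=\int_0^{\zeta(10)}v\sqrt{1+v'^2}\,dz$.

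\begin{lemma}\label{lem:calib}
Let $v\ge W$ be Lipschitz and nondecreasing, with $v(0)=s\le q(10)$ and
$v(\zeta(10))=10$. Then
\[
 a(v)-a(W)\ge-\int_{p_0}^sN(p)\,dp .
\]
Equality holds if $N(s)=0$ and $v$ follows $C_s$ up to its point of tangency
with $W$, and $W$ afterwards.
\end{lemma}

\begin{proof}
Let $P(r):=\max\{q(r),s\}$ for $r\ge s$. By the Cauchy-Schwarz inequality,
$v\sqrt{1+v'^2}\ge\sqrt{v^2-P(v)^2}\,v'+P(v)$. We integrate the last term by
parts and use $z\le\zeta(v(z))$ and $P'\ge0$. This gives
\[
 a(v)\ge\Psi(s):=\int_s^{10}\Big(\sqrt{r^2-P^2}-\zeta P'\Big)\,dr+q(10)\zeta(10).
\]
Equality holds in the stated case, and also for $v=W$, $s=p_0$. Finally, if
$q(R)=s>p_0$, then $\Psi'(s)=-\Phi(s,R)+\zeta(R)=-N(s)$.
\end{proof}

\step{The initial set}
Fix a smooth $1$-periodic function $\mu$ that vanishes near the integers and
satisfies $\|\mu\|_{C^2}\le1/20$ and
\[
 \int_0^y\mu\le0\ \ \text{for }y\ge0,\qquad\int_0^1\mu<0,\qquad
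 \mu(y_*)>0\ \ \text{for some }y_*\in(0,1).
\]
For $k\ge2$ let $\delta_k:=2^{-k^2}$ and
\[
 m(p):=\delta_k^2\,\mu\big((p-1)/\delta_k\big)\qquad\text{for }p\in[1+2^{-k},1+2^{1-k}] .
\]
Let $m:=0$ elsewhere. Then $m\in C^{1,1}$, $|m''|\le1/20$, and $\int_1^pm<0$
for all $p>1$.

Let $W_0$ be the profile of $N=m$, with $p_0=1$. It follows $C_1$ near $z=0$
and the cone $r=\lambda z$ near $z=Z:=10/\lambda$. Beyond $Z$ we continue it
smoothly by a strictly convex cap, which lies strictly inside the cone.
Reflecting in $\{z=0\}$, we obtain the boundary of a mean convex set $E_0$ of
class $C^{1,1}$.

A proper weak flow $u$ from $E_0$ exists by \cite[Thms.~2.1 and 3.1]{HI1},
applied to smooth approximations of $E_0$ with uniformly bounded curvature. By
uniqueness, $u=u(r,z)$ and $u$ is even in $z$.

We claim that $\Sigma_0^+=\Sigma_0$. Any component of
$\Sigma_0^+\setminus\Sigma_0$ is a minimal surface of revolution, tangent to
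$\Sigma_0$ along its boundary. It is not planar, since $\Sigma_0$ is horizontal
only at the poles. So it is generated by an arc of a catenary. Along such an
arc $dr/dz$ increases, and the quantity differentiated in \eqref{firstint} is
constant.

Suppose that both ends of the arc lie in $\{z\ge0\}$. If the slope at the lower
end is negative, both ends lie on the cap, where the slope decreases; this is
impossible. Otherwise both slopes are nonnegative, and \eqref{firstint} forces
both ends to lie on $C_1$, so that the arc belongs to $\Sigma_0$. Hence the arc
crosses $\{z=0\}$, and by symmetry it lies on some $C_p$ with $p>1$. Since
$C_p$ cannot touch the cap, it is tangent to $W_0$, and $m(p)=0$.
Lemma~\ref{lem:calib} gives $|\Sigma_0^+|-|\Sigma_0|=-4\pi\int_1^pm>0$, which
contradicts Theorem~\ref{teo:HI}(c).

\step{Shape of the leaves}
For small $t$, the leaves $\Sigma_t$ and $\Sigma_t^+$ are therefore $C^1$-close
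to $\Sigma_0$. Near the slab $|z|\le Z$ they are graphs $r=w(z,t)$ and
$r=w^+(z,t)$. Their neck radii $s(t):=w(0,t)$ and $s^+(t):=w^+(0,t)$ tend to
$1$ as $t\to0$.

These graphs are nondecreasing on $[0,Z]$. Indeed, for small $h>0$ compare
$\min\{u(r,z+h),t\}$ with $\min\{u(r,z),t\}$ in the part of the slab
$-h/2<z<Z$ that lies outside the translate $\overline{E_0}-he_z$. The first
function does not exceed the second on the boundary. At $z=-h/2$ this holds by
symmetry, at $z=Z$ because the slopes are close to $\lambda$, and on the
translate of $\Sigma_0$ because $W_0$ increases. Theorem~\ref{teo:HI}(d) gives
the claim.

By \eqref{firstint} and $H\ge0$, a leaf $r=v(z)$ with neck radius $s$ satisfies
$v'\le\sqrt{v^2/s^2-1}$ on $[0,Z]$. Hence
\begin{equation}\label{inside}
 v(z)\le s\cosh(z/s).
\end{equation}
Since $v\ge W_0$, this implies $m(s)\le0$. Thus the neck radius never takes a
value $p$ with $m(p)>0$. It follows that, for large $k$, all the times
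\[
 t_j:=u(p_j,0),\qquad p_j:=1+2^{-k}+(j+y_*)\delta_k,\qquad0\le j<2^{k^2-k-1},
\]
are jump times, with $s(t_j)<p_j<s^+(t_j)$. They are nondecreasing in $j$. It
remains to show that they are well separated.

We first bound them from above. Let $p:=1+2^{1-k}$, and let $G\supset E_0$ be
obtained by replacing the neck of $E_0$ with $C_p$. By \eqref{outmin} and
Lemma~\ref{lem:calib}, $\int_{G\setminus E_0}|\nabla u|\le C2^{-k}\delta_k^2$.
Integrating along radial segments, we find $z\in[0,1/2]$ such that
\[
 u\big(p\cosh(z/p),z\big)<T_k:=C2^{-k}\delta_k^2 .
\]
For such $z$, the function $s\mapsto s\cosh(z/s)$ is increasing on
$[1,\infty)$. So \eqref{inside} gives $s(T_k)>p$, and $t_j<T_k$ for all $j$.

\step{A barrier}
Fix a smooth convex function $\chi$ with $\chi=0$ on $(-\infty,2]$ and $\chi>0$
on $(2,\infty)$. Then
\[
 Z':=\max_{1\le p\le10}\big(\Phi(p,10)-m(p)-\chi(p)\big)<Z .
\]
The next lemma says that, ahead of its neck, the leaf has moved by $O(T_k)$
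only. This is much less than the amplitude $\delta_k^2$ of the oscillations.

\begin{lemma}\label{lem:barrier}
There is $C_*$ such that, for large $k$ and all $j$, every point of $E_{t_j}$
with $0\le z\le Z$ and $r\le10$ satisfies
\[
 z\ge\Phi(p,r)-m(p)-\chi(p)-C_*T_k\qquad\text{whenever }p_j+\delta_k\le p\le r .
\]
\end{lemma}

\begin{proof}
Let $\ell:=\sqrt{T_k}$. For $t\ge0$ and $p\ge p_j$ set
\[
 B(p,t):=m(p)+\chi(p)+Kt+\Theta,\qquad
 \Theta:=10\exp\Big(\frac{Kt}{\ell^2}-\frac{p-p_j}\ell\Big).
\]
Let $\zeta(r,t)$ be the envelope \eqref{env} of $B(\cdot,t)$, with $p_0=p_j$.
The open set
\[
 \Omega:=\{p_j<r<10,\ 0<z<\zeta(r,0)\}
\]
does not meet $\overline{E_0}$, since $B\ge m$. Define $\hat u>0$ on $\Omega$
by $\zeta(r,\hat u)=z$. As $\Phi-B<0$ at $p=p_j$, the maximizer is interior
wherever $\zeta\ge0$, and $\hat u$ is smooth.

The level sets of $\hat u$ move with normal speed $B_t\tanh\omega$. By
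\eqref{Henv}, this speed exceeds $1/H$ if and only if
\[
 B_t>p^2\sinh^2\omega\,B_{pp}+p\cosh^2\omega\coth\omega
\]
at the maximizer. There $\coth\omega=\omega-B_p$ and $p\cosh\omega=r\le10$. So
the right hand side is at most
$100(3+|B_p|+|B_{pp}|)\le C(1+\Theta/\ell^2)$, while $B_t=K(1+\Theta/\ell^2)$.
Fixing $K$ large, independently of $k$ and $j$, we obtain
\begin{equation}\label{subsol}
 \dive X>|\nabla\hat u|\quad\text{in }\Omega,\qquad X:=\nabla\hat u/|\nabla\hat u| .
\end{equation}

We claim that $u\ge\min\{\hat u,t_j\}$ in $\Omega$. The argument is a variant
of the proof of \cite[Thm.~2.2]{HI1}. Let $v:=b(\hat u)$, where $b$ is smooth,
$b(0)=0$, $0<b'\le1$ and $b<t_j$. Then $v$ also satisfies \eqref{subsol}, with
the same $X$. Moreover, $v\le u$ on $\partial\Omega$. Indeed, $v=0$ on
$\{z=\zeta(r,0)\}$. On $\{z=0\}$ we have $u\ge t_j$, because $s(t_j)<p_j$. On
$\{r=10\}$ we have $z\le Z'$, so $u\ge c>t_j$ for large $k$.

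Suppose that $\max(v-u)>0$. For small $\eps>0$, the function
$e:=(v-u-\max(v-u)+\eps)^+$ is supported in a fixed compact subset of $\Omega$.
Testing \eqref{weak} with $u+e$ and with $u+e^2/2$, we get
\[
 \int e\dive X=-\int X\cdot\nabla e\le\int_{\{e>0\}}\big(|\nabla u|-|\nabla v|\big)
 \le\int e|\nabla u|\le\int e|\nabla v|+C\eps\int e .
\]
For small $\eps$ this contradicts \eqref{subsol}. Hence $v\le u$, and the claim
follows by letting $b$ tend to $\min\{\cdot,t_j\}$.

Thus the points of $E_{t_j}$ under consideration satisfy $z\ge\zeta(r,t_j)$.
Finally, $\ell\log(1/T_k)\le Ck^22^{-k/2}\delta_k\le\delta_k$ for large $k$. So
$\Theta\le10e^KT_k$ for $p\ge p_j+\delta_k$ and $t\le T_k$, which proves the
lemma.
\end{proof}

\step{Conclusion of the proof}
Let $i\ge j+2$ and $N:=m+\chi+C_*T_k$. Since $T_k=o(\delta_k^2)$, we can choose
$p_0\in[p_j+\delta_k,p_j+2\delta_k]$ with $N(p_0)<0$. Let $W$ be the
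corresponding profile. It is defined on an interval $[0,Z'']$ with $Z''\le Z'$.
Lemma~\ref{lem:barrier} says that $w(\cdot,t_j)\le W$.

Set $v:=w^+(\cdot,t_i)$ and $s:=v(0)$. Then $p_0\le p_i<s\le s(T_k)$. For large
$k$ we also have $s<2\le q(10)$ and $v(Z'')<10=W(Z'')$. We replace $v$ by
$\min\{v,W\}$ on $[0,Z'']$, and symmetrically for $z<0$. The resulting surface
still encloses $E_{t_j}$, so by \eqref{outmin} its area is at least
$|\Sigma_{t_j}|$. Lemma~\ref{lem:calib} then gives
\[
 \frac{|\Sigma_{t_i}^+|-|\Sigma_{t_j}|}{4\pi}\ge a(v)-a(\min\{v,W\})
 =a(\max\{v,W\})-a(W)\ge-\int_{p_0}^sN .
\]
Let $L:=\min\{s-p_0,2^{-k}\}$. The point $p_0$ lies at distance at least
$2^{-k-2}$ from the right end of $[1+2^{-k},1+2^{1-k}]$. Hence the properties
of $\mu$ yield
\[
 -\int_{p_0}^sN\ge c\,\delta_k^2L-C\delta_k^3-C2^{-k}\delta_k^2(s-p_0).
\]
The last term is $o(\delta_k^2L)$ as $k\to\infty$, because both $2^{-k}$ and
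$s-p_0$ tend to zero. Moreover, $L\ge(i-j-2)\delta_k$. By
Theorem~\ref{teo:HI}(c), there is therefore an integer $j_0$, independent of
$k$, such that
\[
 t_i-t_j\ge c\,\delta_k^3\qquad\text{whenever }i-j\ge j_0 .
\]
We have found at least $c\,2^{k^2-k}$ jump times in $(0,T_k)$ with mutual
distances at least $c\,2^{-3k^2}$. Letting $k\to\infty$, we see that the upper
box dimension of the jump times in $(0,T]$ is at least $1/3$. The opposite
inequality follows from Theorem~\ref{teo:dim}. \qed

\end{document}
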